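# A rank one converse theorem for special cycles on unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_{2r}$ over an imaginary quadratic field, with $r\ge2$ and root number $-1$. We prove that if its $p$-adic Bloch–Kato Selmer group has dimension one, then this group is spanned by the Abel–Jacobi class of a special cycle on a Shimura variety for $U(2r-1,1)$. We assume that $p$ is split and ordinary, that the Galois representation is irreducible, and that the weight has a small gap at the center.

## 1. Introduction

### 1.1. Main result

Let $F\subseteq\mathbb C$ be an imaginary quadratic field, $r\ge2$ and $N=2r$. Let $\Pi$ be a conjugate self-dual cuspidal representation of $\mathrm{GL}_N(\mathbb A_F)$, with $\Pi_\infty$ induced from characters $(z/\bar z)^{h_i}$, where $h_1>\dots>h_N$ lie in $\frac12+\mathbb Z$. Let $\rho$ be its $p$-adic Galois representation, twisted to have weight $-1$.

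Suppose that $\varepsilon(\frac12,\Pi)=-1$. The local root numbers then single out a hermitian space $V$ of signature $(N-1,1)$, and $\Pi$ descends to cuspidal representations $\pi$ of $U(V)$, which we call *adapted* (Definition 3.1). Kudla's special cycles of codimension $r$ on the Shimura variety of $V$, taken with coefficients, give a space $\Theta(\pi)$ of Selmer classes (Definition 2.1). They are expected to behave like Heegner points.

**Conjecture 1.1** (see Disegni [Dis] for the case of minimal weight). *We have $\Theta(\pi)\ne0$ if and only if $\dim H^1_f(F,\rho)=1$.*

Euler systems bound Selmer groups once a period or a cycle is known to be nonzero, as in Liu–Tian–Xiao–Zhang–Zhu [LTXZZ], Disegni [Dis] and Corato-Zanarella [CZ]. Li–Liu [LL] and Disegni–Liu [DL] obtain nonzero cycles from a simple zero of an $L$-function. The converse direction asks for a nonzero cycle given only the dimension of the Selmer group. For elliptic curves it goes back to Skinner [Ski] and W. Zhang [Zha], and a proof at all primes has been announced by OpenAI (see [BT]). We prove it in every rank $N\ge4$ under the following assumptions.

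- **(A1)** $h_r\ge\frac52$ and $h_{r+1}\le-\frac52$.
- **(A2)** $p$ splits in $F$, and $\Pi$ is unramified and ordinary above $p$.
- **(A3)** $\rho$ is absolutely irreducible.

**Theorem 1.2.** *Suppose that $\varepsilon(\frac12,\Pi)=-1$ and that (A1)–(A3) hold. If $\dim H^1_f(F,\rho)\le1$, then for every adapted $\pi$ we have*
$$\Theta(\pi)=H^1_f(F,\rho)\ne0 .$$

Thus, in Selmer rank one, the Selmer group is spanned by an algebraic cycle, as the Beilinson–Bloch–Kato conjecture predicts.

**Remark 1.3.** Some comments on the scope of the theorem are in order.

1. There is no condition on the residual representation, on the ramification away from $p$, on the localization of the Selmer group at $p$, or on $p$-adic heights.
2. Representations of symplectic type, which are the subject of [CZ], are allowed. The minimal weight and the fields $F^+\ne\mathbb Q$ treated there are not covered. Nor do we prove that $L'(\frac12,\Pi)\ne0$.
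3. We use the endoscopic classification for unitary groups [Mok, KMSW], for generic parameters only. See [BCGP, §1] for the status of its foundations.

**Theorem 1.4.** *Let $f$ be a non-CM newform of even weight $k\ge6$ and trivial character, and let $p$ be a good ordinary prime for $f$ which splits in $F$. Let $r\ge2$, and let $\rho$ be the twist of weight $-1$ of $\mathrm{Sym}^{2r-1}\rho_f|_{\Gamma_F}$. If $\rho$ has root number $-1$ and $\dim H^1_f(F,\rho)=1$, then $H^1_f(F,\rho)$ is spanned by the class of a special cycle.*

### 1.2. Strategy and new obstacles

The proofs for elliptic curves convert a Heegner point into a period by a reciprocity law, and then use congruences with cusp forms. We instead locate the cycle class as an extension in the cohomology of a larger Shimura variety, and we determine this extension by deforming it.

The Shimura variety $X$ of $U(N-1,1)$ lies in the boundary of a Shimura variety $Y$ of $U(N,2)$. Let $\epsilon$ be the cyclotomic character. At the Hecke eigensystem of $1\oplus\rho\oplus\epsilon$, the cohomology of $Y$ is built from constituents of
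$$\wedge^2(1\oplus\rho\oplus\epsilon)=\rho\oplus(\epsilon\oplus\wedge^2\rho)\oplus\rho(1).$$
A special cycle of middle dimension on $Y$ gives a nonzero functional $\mathcal P$ on the interior cohomology. If the special classes on $X$ vanish, then $\mathcal P$ extends equivariantly to the full cohomology. On the other hand, this cohomology is a quotient of a lattice in a family $\wedge^2\mathcal V$, with $\mathcal V$ generically irreducible. In Selmer rank one we determine enough of this lattice to see that $\mathcal P$ cannot extend.

There are three obstacles.

1. The point at which we deform is critical. The family contains non-classical classes, which come from an ordinary family in a non-dominant weight, and we do not know that either family is smooth. We treat both over one Hecke algebra, and we factor a weight variable in a way that makes these classes harmless (Proposition 5.3).
2. We need the multiplicity of a non-tempered representation of $U(N,2)$. We obtain it from an Euler characteristic.
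3. If $\rho$ is symplectic, then $\epsilon$ also occurs in $\wedge^2\rho$. We separate the two copies by deforming $\mathcal P$ away from the symplectic locus.

The use of boundary cohomology to construct extensions is due to Harder [Har]. The boundary behaviour of special classes was studied for orthogonal groups by Funke–Millson [FM]. The deformation of $1\oplus\rho\oplus\epsilon$ and much of its Galois theory come from Bellaïche–Chenevier [BC], who used it to construct Selmer classes. For the lattices at a critical Eisenstein point of $\mathrm{GL}_2$, see Loeffler–Rivero [LR].

### 1.3. Outline of this article

Section 2 relates special cycles on $X$ and on $Y$. Section 3 constructs $\mathcal P$. Section 4 introduces the two families, and Section 5 studies their Galois representations. Section 6 determines the lattice and proves the theorems. The appendix contains two lemmas used in Section 5.

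### 1.4. Conventions and notations

- We fix $\mathbb C\simeq\overline{\mathbb Q}_p$ and a sufficiently large finite extension $E/\mathbb Q_p$.
- $\Gamma_F$ is the absolute Galois group and $c$ is complex conjugation. The character $\epsilon$ has Hodge–Tate weight $1$ and Weil weight $-2$.
- Parabolic induction is normalized. Theta lifts use trivial splitting characters.
- $W_\nu$ is the algebraic representation of highest weight $\nu$, and also the associated local system, which has weight $0$.
- We put $n=N+2$ and $d=2N$. Assumptions (A1)–(A3) are in force throughout.

## 2. Special cycles and the boundary

### 2.1. Set-up

Let $V$ have signature $(N-1,1)$, and let $\tilde V$ be the sum of $V$ and a hyperbolic plane. Put $G=U(V)$ and $\tilde G=U(\tilde V)$. Their Shimura varieties $X$ and $Y$ are defined over $F$ and have dimensions $N-1$ and $d$. They become of PEL type after taking the product with a Shimura variety of dimension zero [RSZ].

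Let $\pi$ be a cuspidal representation of $G(\mathbb A)$ with base change $\Pi$, contributing to $H^*(X,W_\mu)$. Assumption (A1) says that $\mu_r\ge2$ and $\mu_{r+1}\le-2$. Put
$$\lambda=(\mu_1-1,\dots,\mu_r-1,\,0,0,\,\mu_{r+1}+1,\dots,\mu_N+1).$$
The infinitesimal character of $W_\lambda$ is that of $W_\mu$ with $\pm\frac12$ inserted. We use the following known facts.

- **(F1)** [Sch] A spherical Hecke eigensystem in the classical or completed cohomology of $\tilde G$, or of a Levi subgroup, gives a semisimple $n$-dimensional representation $\tilde\rho$ of $\Gamma_F$ with $\tilde\rho^c\simeq\tilde\rho^\vee(1)$. For the Levi subgroup $\mathrm{GL}_1(F)\times G$, it has summands of dimensions $1,N,1$. For the other proper Levi subgroups, its constituents have dimension $<N$.
- **(F2)** [Mok, KMSW, Car] A cohomological cuspidal representation of $G$ or $\tilde G$ with regular weight, or with cuspidal base change, is tempered and has multiplicity one. Its Galois representation is pure of weight $-1$ and satisfies local-global compatibility.
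- **(F3)** [Wed] At a good split place, Frobenius on $H^*(Y_{\bar F},W_\nu(N+1))$ is killed by the Hecke polynomial which specializes to its characteristic polynomial on $\wedge^2\tilde\rho$. This fixes the choice between $\tilde\rho$ and $\tilde\rho^c$, and we make the same choice for $\rho$.
- **(F4)** [LS] For regular $\nu$, we have $H^i(Y_{\bar F},W_\nu)=0$ for $i<d$. The interior and intersection cohomology are then cuspidal and lie in degree $d$.

By (A3) and (F2), the cohomology $H^*(X_{\bar F},W_\mu(r))$ localized at $\Pi$ lies in degree $N-1$. It equals $\bigoplus\pi_{1,f}\otimes R_{\pi_1}$, summed over the finite parts of the representations $\pi_1$ with base change $\Pi$. Each $R_{\pi_1}$ is pure of weight $-1$ and has dimension $N$.

For $x\in V^r$ with positive definite Gram matrix, let $H_x=U(x^\perp)$. For $g\in G(\mathbb A_f)$, translation by $g$ gives a finite map $Z(x,g)\to X$ from a Shimura variety of $H_x$, of codimension $r$. By strong approximation and the reciprocity law, the tower for $H_x$ is connected over $F$. So the sections of $W_\mu$ on $Z(x,g)$ are the vectors in $W_\mu^{H_x}$. Each of them has a class in $H^N(X,W_\mu(r))$, which we call a *special class*.

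**Definition 2.1.** Project the special classes to $\pi_f\otimes H^1(F,R_\pi)$ and apply all linear forms on $\pi_f$. The span of the results is $\Theta(\pi)\subseteq H^1(F,R_\pi)$.

The $H_x$-invariant tensors are generated by the $x_i$, their conjugates and the hermitian form. Hence special classes come from algebraic cycles on fibre products of the universal abelian schemes. The associated extensions are de Rham, so purity gives $\Theta(\pi)\subseteq H^1_f(F,R_\pi)$. Under the hypotheses of Theorem 1.2 we will also show that $R_\pi\simeq\rho$.

### 2.2. Boundary cohomology

For a finite place $v$, let $J_v$ be the Langlands quotient of $\mathrm{Ind}(|\cdot|_F^{1/2}\otimes\pi_v)$, and let $J=\bigotimes J_v$. Choose a finite set $\Sigma\not\ni p$ of primes and a neat level $K\subseteq\tilde G(\mathbb A_f)$ with $J^K\ne0$. We take $K$ hyperspecial outside $\Sigma\cup\{p\}$, and $K_p$ the upper Iwahori subgroup $\mathrm{Iw}\subseteq\mathrm{GL}_n(\mathbb Q_p)$.

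Let $U_i$, for $0\le i<n$, be the integrally normalized Hecke operator of $\mathrm{diag}(1^i,p^{n-i})$. For a weight $\nu$ put $\kappa_i=\nu_i+r+2-i$. At one of the two places $\mathfrak p\mid p$, an unramified eigenclass of weight $\nu$ has Hodge–Tate weights $\kappa_i$ and crystalline Frobenius eigenvalues $\varphi_i=p^{-\kappa_i}u_i$. Here $u_1\cdots u_i$ is the eigenvalue of $U_i$, up to a power of the central unit $U_0$.

In weight $\lambda$, let $\mathfrak m$ be the eigensystem of $1\oplus\rho\oplus\epsilon$ with
$$\varphi_{r+1}=1,\qquad\varphi_{r+2}=p^{-1},$$
and with the eigenvalues of $\rho$ in their ordinary order. Then $U_{r+1}$ has slope $1$, and all other $U_i$ have slope $0$. The $\varphi_i$ are distinct, so this ordering occurs once in the corresponding principal series. It occurs in $J_p=\mathrm{Ind}(\pi_p\otimes1_{\mathrm{GL}_2})$, because the trivial representation of $\mathrm{GL}_2$ has slope $1$.

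Let $\mathbb H_\Sigma$ be the Hecke algebra of $K_\Sigma$. Let $e\in\mathbb H_\Sigma$ act on the cohomology groups below as an idempotent, of rank one on $J_\Sigma^{K_\Sigma}$ and zero on all other simple subquotients. Put
$$\mathsf H^i_?=e\,H^i_?(Y_{\bar F},W_\lambda(N+1))_{\mathfrak m},\qquad ?\in\{\emptyset,c,\partial\}.$$

Let $\mathrm{Fr}\in\Gamma_F$ be a geometric Frobenius at a split place outside $\Sigma\cup\{p\}$. For a finite-dimensional $E[\mathrm{Fr}]$-module $M$, let $M^{[k]}$ be the summand on which the eigenvalues are Weil numbers of weight $-k$. By Hensel's lemma, this notation extends to finite modules and perfect complexes over a henselian local $E$-algebra.

**Proposition 2.2.** *We have $\mathsf H^{d-1}_\partial\simeq R_\pi(1)$ and $\mathsf H^d_\partial\simeq R_\pi$, and $\mathsf H^i_\partial=0$ otherwise.*

*Proof.* Let $j:Y\to Y^*$ be the minimal compactification, and let $X_1$ be the union of the strata attached to isotropic lines. By (F1) and (A3), only $\mathrm{GL}_1(F)\times G$ contributes, and only through $|\cdot|_F^{\pm1/2}$ and $\Pi$.

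By Pink [Pin], $R^qj_*W_\lambda|_{X_1}$ is given by Kostant's formula, as the sum of the representations of highest weight $w\cdot\lambda$ with $\ell(w)=q$. A contributing $w$ must move the entries $\pm\frac12$ to the first and last positions. There are two such elements. They have lengths $N$ and $N+1$, and give the weights $(-r,\mu,r)$ and $(-r-1,\mu,r+1)$. The corresponding local systems are $W_\mu(-r)$ and $W_\mu(-r-1)$.

Thus, before applying $e$, we obtain sums of $\mathrm{Ind}(|\cdot|_F^{\pm1/2}\otimes\pi_{1,f})^K_{\mathfrak m}$, tensored with $R_{\pi_1}(1)$ in degree $d-1$ and with $R_{\pi_1}$ in degree $d$. By the Langlands classification, $J$ occurs in such an induced representation only if $\pi_{1,f}=\pi_f$, and then once. ∎

Interior cohomology in degree $i$ is pure of weight $i-d-2$. The long exact sequence therefore gives the following.

**Corollary 2.3.**

1. *$\mathsf H^{i,[2]}=0$ for $i\ne d$, and $\mathsf H_c^{d,[2]}=\mathsf H^{d,[2]}$.*
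2. *$\mathsf H^{i,[1]}=0$ for $i\ne d,d+1$, and $\mathsf H^{d,[1]}$ injects into $R_\pi$.*

### 2.3. The boundary of a special cycle

For a positive definite $x\in\tilde V^r$ and $g\in\tilde G(\mathbb A_f)$, we have in the same way a cycle $\tilde Z(x,g)\to Y$ for the group $\tilde H_x=U(x^\perp)$. It has dimension $N=d/2$. Integration over it against a vector $v\in(W_\lambda^\vee)^{\tilde H_x}$ gives a $\Gamma_F$-equivariant *period*
$$\mathcal P:\mathsf H^d_c\to E(1).$$

**Proposition 2.4.** *If $\Theta(\pi^\vee)=0$, then $\mathcal P$ is the restriction of a $\Gamma_F$-equivariant map $\mathsf H^d\to E(1)$.*

*Proof.* Let $z\in H^d(Y,W^\vee_\lambda(N))$ be the class of the cycle in continuous étale cohomology over $F$. Write $\dagger$ for the summand cut out by the transposes of $\mathfrak m$ and $e$. These projectors lift to cohomology over $F$ by the Hochschild–Serre filtration.

It suffices to show that $z^\dagger$ restricts to zero on the boundary. It then lifts to $H^d(Y^*,j_!W_\lambda^\vee(N))$, and pairing with the lift gives the extension. As in Proposition 2.2, we may replace the boundary by $X_1$.

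Put $\mathcal K=Rj_*W_\lambda^\vee(N)|_{X_1}$. The closure of the cycle meets $X_1$ in the strata attached to isotropic lines $l\subseteq x^\perp$. There it is the special cycle defined by the image of $x$ in $l^\perp/l\simeq V$. So $z|_{X_1}$ comes from $H^d_{Z_1}(X_1,\mathcal K)$, where $Z_1$ is a union of special cycles of codimension $r$.

A local system has no cohomology with supports in $Z_1$ below degree $N$. Hence this class lifts to $H^d_{Z_1}(X_1,\tau_{\le N}\mathcal K)$. By purity, its image in $H^N(X_1,\mathcal H^N\mathcal K)$ is a sum of classes of components of $Z_1$ with coefficients.

The proof of Proposition 2.2, applied to $\pi^\vee$, shows that
$$H^d(X_1,\tau_{\le N}\mathcal K)^\dagger\xrightarrow{\ \sim\ }H^N(X_1,\mathcal H^N\mathcal K)^\dagger=H^1(F,R_{\pi^\vee}).$$
Each stratum is covered by the product of $X$, at some level, with a finite $F$-scheme. The projection to the right side consists of pullback to these covers, pushforward to $X$, projection to the summand $W_\mu^\vee(r)$, and linear forms on $\pi_f^\vee$. So our class lands in $\Theta(\pi^\vee)=0$. ∎

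## 3. A theta lift with nonzero period

Let $G'=U(r,r)$ be the unitary group of the split skew-hermitian space of rank $N$.

**Definition 3.1.** The representation $\pi$ is *adapted* if $\pi_v$ has a nonzero theta lift to $G'(\mathbb Q_v)$ for every finite $v$.

This property passes to $\pi^\vee$. In equal rank, a tempered representation of $G'(\mathbb Q_v)$ lifts to exactly one hermitian space. That space is determined up to its signature by the local root number, and the lift preserves $L$-parameters [GI, Pau].

**Lemma 3.2.** *If $\varepsilon(\frac12,\Pi)=-1$, then an adapted pair $(V,\pi)$ exists.*

*Proof.* Take a member of the packet of $\Pi$ on $G'$ which is holomorphic at infinity. Since $h_r>0>h_{r+1}$, its archimedean lift lives on the definite space. The product of the invariants of the local spaces is the global root number, which is $-1$. Changing the signature to $(N-1,1)$ therefore gives a global space $V$. By the multiplicity formula, the product of the finite local lifts is the finite part of a cuspidal representation of $U(V)$. ∎

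From now on $\pi$ is adapted. Realize $W^\vee_\lambda$ as the regular functions on $\mathrm{GL}_n$ with $f(gb)=\lambda(b)f(g)$ for upper triangular $b$. After extending scalars, $x\in\tilde V^r$ gives vectors $y_a$ and covectors $y_a^*$. Let $g_b$ be the columns of $g$, and $g_b^*$ the rows of $g^{-1}$. Put
$$\Delta_i(g)=\det\big(y_a^*(g_b)\big)_{a,b\le i},\qquad\Delta_i'(g)=\det\big(g^*_{n+1-b}(y_a)\big)_{a,b\le i},$$
$$v_x=\prod_{i=1}^r\Delta_i^{\lambda_i-\lambda_{i+1}}(\Delta_i')^{\lambda_{n-i}-\lambda_{n+1-i}}\in W_\lambda^\vee .$$
The map $x\mapsto v_x$ is polynomial and equivariant, so $v_x$ is fixed by $\tilde H_x$. By (A1), $\Delta_r$ divides $v_x$.

**Proposition 3.3.** *For some $x$ and $g$, the period $\mathcal P$ attached to $\tilde Z(x,g)$ and $v_x$ is nonzero on $\mathsf H_c^d$. In particular $\mathsf H^{d,[2]}\ne0$.*

*Proof. Step 1: a cuspidal lift.* For finite $v$, let $\pi'_v$ be the representation of $G'(\mathbb Q_v)$ corresponding to $\pi_v^\vee$. Let $\pi'_\infty$ be the holomorphic discrete series corresponding to the representation $W_\mu$ of the compact group $U(N)$. Then $\pi'$ lies in a packet with cuspidal parameter, so it is cuspidal automorphic [Mok].

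Its lift to $V$ vanishes at infinity, so its lift $\tilde\pi$ to $\tilde V$ is cuspidal. If $\tilde\pi\ne0$, then it is irreducible and has the infinitesimal character of $W_\lambda$. Its finite part is $J^\vee$, by [AG, Theorem 4.3] and [Min].

*Step 2: a nonzero harmonic form.* Let $\varphi_{KM}(x)$ be the closed Kudla–Millson Schwartz form of degree $d$ on the symmetric domain $\mathbb D$ of $\tilde G$ [KM]. Put $\varphi(x)=\varphi_{KM}(x)\otimes v_x$.

Choose an orthonormal basis whose negative vectors are those numbered $r+1$ and $r+2$. Let $z'$ and $z''$ be the $r\times r$ matrices of the first and last $r$ coordinates of $x$. The form $\varphi_{KM}$ is obtained from the Gaussian $\varphi_0$ by applying the operators
$$\sum_b(\bar z_{ba}-\pi^{-1}\partial_{z_{ba}})\,\xi_{bm},\qquad\sum_b(z_{ba}-\pi^{-1}\partial_{\bar z_{ba}})\,\bar\xi_{bm},$$
for all $a\le r$ and both negative indices $m$. Here $b$ runs over the positive indices, and the $\xi_{bm}$ are the standard cotangent vectors. So one coefficient of $\varphi_{KM}$ is a nonzero multiple of $\overline{\det z'}^{\,2}(\det z'')^2\varphi_0$. Evaluating $v_x$ at $1$, we find that $\varphi$ has a coefficient
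$$\phi=v_x(1)\,\overline{\det z'}^{\,2}(\det z'')^2\varphi_0=\phi^+\otimes\varphi_0^-,$$
where the factors involve the positive and the negative coordinates respectively.

The polynomial in $\phi^+$ is antiholomorphic in $z'$ and holomorphic in $z''$, so it is harmonic. By [KV], $\phi^+$ is a vector in the lowest $K'$-type of the holomorphic discrete series corresponding to $W_{\mu+(1^r,(-1)^r)}$, where $K'=U(r)\times U(r)$. This type is $\varsigma\otimes\beta$, where $\varsigma$ is the lowest $K'$-type of $\pi'_\infty$ and $\beta^{-1}$ is the character by which $K'$ acts on $\varphi_0^-$.

Matrix coefficients of a lowest $K'$-type are given by the Harish-Chandra projection $k(g)\in K'_{\mathbb C}$. So for a suitable $f_\infty\in\varsigma$ we have
$$\langle\omega(g)\phi,\phi\rangle=\langle\pi'_\infty(g)f_\infty,f_\infty\rangle\,|\beta(k(g))|^2 .$$
The archimedean doubling integral $\int\langle\omega(g)\phi,\phi\rangle\overline{\langle\pi'_\infty(g)f_\infty,f_\infty\rangle}\,dg$ is therefore positive.

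The finite doubling integrals are nonzero for suitable data, because the local lifts are nonzero. Also $L(\frac32,\Pi)\ne0$. The Rallis inner product formula [GQT, §11] now gives $f\in\pi'$ and $\phi_f$ such that the form $\tau=\theta(f,\varphi\otimes\phi_f)$ is nonzero. It is harmonic by Kuga's lemma. Its conjugate Hodge dual $\eta$ is a cuspidal harmonic form with values in $W_\lambda$. It is $J$-isotypic, and $\int\tau\wedge\eta\ne0$.

*Step 3: a nonzero period.* The automorphic form $\Psi(g')=\int\theta(g',\varphi\otimes\phi_f)\wedge\eta$ on $G'$ pairs nontrivially with $f$. It has the Satake parameters of $\pi'$, so it is cuspidal. By Howe duality it is $\pi'_\infty$-isotypic. So its Fourier coefficients are supported on positive definite matrices. By real approximation, one of them is nonzero at $g'=1$ after translating $\phi_f$.

Unfolding this coefficient gives $x$ and $g$ for which the integral of $\varphi_{KM}(x)\wedge\eta_{x,g}$ over $\mathbb D$, modulo an arithmetic subgroup of $\tilde H_x$, is nonzero. Here $\eta_{x,g}$ is the average over $\tilde H_x(\mathbb Q)\backslash\tilde H_x(\mathbb A)$ of the $g$-translate of $\langle\eta,v_x\rangle$. It is a closed $\tilde H_x(\mathbb R)$-invariant form, and it grows at most exponentially in the distance from the subdomain $\mathbb D_x$.

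If the period of $\eta$ vanished, then $\eta_{x,g}$ would restrict to zero on $\mathbb D_x$. The geodesic retraction onto $\mathbb D_x$ would give an invariant primitive of exponential growth. Since $\varphi_{KM}(x)$ is closed and decays faster than any exponential, Stokes' theorem would make the integral zero.

So the period is nonzero on a copy of $J$ in compactly supported cohomology. Since $J$ is irreducible, some translate of the period is nonzero on $eJ^K_{\mathfrak m}$. The last assertion follows from Corollary 2.3. ∎

We fix such a $\mathcal P$.

## 4. Overconvergent cohomology

### 4.1. Set-up

We use the finite slope theory of [Urb, Han]. The Galois action comes from viewing distribution modules over small discs as profinite étale sheaves, as in [CHJ].

Let $\Lambda$ be the analytic local ring at $\lambda$ of the space of characters of $(\mathbb Z_p^\times)^n$. It is regular and henselian of dimension $n$. Let $\nu$ be its universal character, and put
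$$t=\kappa_{r+1}-\kappa_{r+2}-1\in\Lambda .$$
Let $\mathcal A_\nu$ be the locally analytic functions on $\mathrm{Iw}$ with $f(gb)=\nu(b)f(g)$, and let $\mathcal D_\nu$ be the dual. There is a surjection $\mathcal D_\lambda\to W_\lambda$.

Let $\alpha$ be the simple root in position $r+1$. Modulo $t$, right differentiation along $-\alpha$ gives a map
$$\vartheta:\mathcal D_{\nu-\alpha}\to\mathcal D_\nu .$$
We multiply $U_{r+1}$ on the source by $p$, so that $\vartheta$ is Hecke equivariant.

Take the cohomology of $Y_{\bar F}$ with coefficients in $\mathcal D_\nu$, in $\mathcal D_{\nu-\alpha}$, and in the cone of $\vartheta$. Twist by $N+1$ and localize at $\mathfrak m$. For each support condition $?$, this gives perfect complexes over $\Lambda$, $\Lambda$ and $\Lambda/t$ respectively.

The algebra $\mathcal R$ generated by $\Lambda$ and $\mathbb H_\Sigma$ acting on these complexes is finite over $\Lambda$. Choose a primitive idempotent $e\in\mathcal R$ attached to the simple module $J_\Sigma^{K_\Sigma}$. Its reduction serves as the $e$ of §2.2. We denote the three resulting summands by
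$$C_?,\qquad C'_?,\qquad C^\flat_?.$$
Note that $C'_?$ is ordinary for its natural normalization.

**Proposition 4.1.** *The cohomology of $C^\flat_?\otimes^{\mathbb L}_{\Lambda/t}E$ is $\mathsf H^*_?$.*

*Proof.* The locally analytic BGG resolution [Urb, §3.3] has terms $\mathcal D_{w\cdot\lambda}$. Write $\lambda-w\cdot\lambda=\sum m_i\alpha_i$ in terms of simple roots. Then $U_i$ has slope at least $m_i$ on the cohomology of that term. So only the weights $\lambda$ and $\lambda-\alpha$ survive at $\mathfrak m$. ∎

### 4.2. Vanishing for the ordinary family

**Proposition 4.2.** *The complex $C'$ is a free $\Lambda$-module placed in degree $d$. Moreover $H^i(C'_c\otimes^{\mathbb L}E)=0$ for $i>d$.*

*Proof.* We use two results on Shimura varieties of Hodge type, which apply to the PEL variant of $Y$. Let $\tilde C_c$ be compactly supported completed cohomology, and let $M$ be an object of category $\mathcal O$ with integral weights.

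- By $p$-adic Eichler–Shimura theory [BCGP, §4.7], $R\mathrm{Hom}_{\mathfrak g}(M,\tilde C_c^{\rm la})^{\rm fs}\otimes\mathbb C_p$ has a finite filtration with graded pieces $HC^{\rm fs}_{{\rm cusp},w}(M\otimes^{\mathbb L}_{U(\mathfrak u_w)}E)$. Here $w$ runs over the Kostant representatives for the Hodge parabolic, and $\mathfrak u_w$ is the $w$-conjugate of its nilradical, of dimension $d$.
- The contravariant functor $HC^{\rm fs}_{{\rm cusp},w}$ has cohomological amplitude $[0,\ell(w)]$. See [BCGP, §4.6] and [BP, §§1.2, 1.4].

A Verma module is free over the enveloping algebra of $\mathfrak u_w\cap\bar{\mathfrak b}$, which has dimension $\ell(w)$. So its $\mathfrak u_w$-homology lies in degrees $\le d-\ell(w)$. For such $M$, the complex above therefore lies in degrees $\le d$.

Its slope zero part at Iwahori level is Hida's ordinary cohomology with compact support. So this vanishes above degree $d$ in every integral weight, dominant or not. This gives the second assertion. By Poincaré duality it also gives $H^i(C'\otimes^{\mathbb L}E)=0$ for $i<d$.

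It remains to see that $C'_\partial\otimes^{\mathbb L}E$ vanishes above degree $d$. The completed cohomology of a Borel–Serre stratum is parabolically induced. The Bruhat filtration on its derived ordinary part ([Hau, §3.3]; compare [ACC+, §5.3]) shows that Kostant's formula holds for ordinary parts in every weight. That is, the graded pieces are the ordinary cohomology of the Levi subgroup in weight $w\cdot(\lambda-\alpha)$, shifted by $\ell(w)$.

As in Proposition 2.2, only $\mathrm{GL}_1(F)\times G$ and the two elements of lengths $N,N+1$ contribute. In both cases the weight on $G$ is $\mu$. This is dominant, so the ordinary cohomology of $X$ is classical and lies in degree $N-1$. The boundary cohomology therefore lies in degrees $d-1$ and $d$. ∎

### 4.3. Deformation of the period

Let $\mathfrak c\subseteq\Lambda$ be the ideal of the line $\lambda+s(1^r,0^{r+2})$. It contains $t$.

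**Proposition 4.3.** *There are $\Lambda[\Gamma_F]$-linear maps $\Phi_m:H^d(C_c^\flat)\to(\Lambda/\mathfrak c)(1)$ which specialize at $\lambda$ to linear forms $\mathcal P_m$ on $\mathsf H^d_c$, with $\mathcal P_m\to\mathcal P$.*

*Proof.* Let $v$ and $\Delta$ be the translates of $v_x$ and $\Delta_r$ by $g_p^{-1}$, viewed as functions on $\mathrm{Iw}$. Put
$$v_m=v\cdot 1_{|\Delta|\ge p^{-m}}\cdot\exp(s\log\Delta).$$
This is a locally analytic function of weight $\lambda+s(1^r,0^{r+2})$. It is invariant under the level subgroup of $\tilde Z(x,g)$, and it is killed by differentiation along $-\alpha$. Integration over $\tilde Z(x,g)$ against $v_m$ defines $\Phi_m$ and $\mathcal P_m$.

By Proposition 4.2, any class in $\mathsf H_c^d$ lifts to a class $\eta\in H^d_c(Y_{\bar F},\mathcal D_\lambda)_{\mathfrak m}$. We must show that its integral against $f=v\cdot1_{|\Delta|<p^{-m}}$ tends to zero.

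Since $U_r$ has slope zero, we can write $\eta=U_r^j\eta_j$, with $\eta_j$ bounded independently of $j$. By the projection formula, the integral becomes an integral of $\eta_j$ against the functions
$$\bar n\mapsto f(\gamma a^j\bar na^{-j}),\qquad a=\mathrm{diag}(1^r,p^{n-r}),\quad\gamma\in\mathrm{Iw},$$
on the lower unipotent subgroup of $\mathrm{Iw}$. For large $j$, the polynomial $\Delta(\gamma a^j\bar na^{-j})$ is congruent to $\Delta(\gamma)$ modulo $p^{m+1}$. Since $\Delta$ divides $v$, each of these functions is either zero or a polynomial of Gauss norm $O(p^{-m})$. So the integral is $O(p^{-m})$. ∎

## 5. Galois representations in the two families

From now on we assume that $\dim H^1_f(F,\rho)\le1$. The same then holds for $\rho^\vee(1)\simeq\rho^c$.

### 5.1. Components

The spherical Hecke operators and the $U_i$, acting on the cohomology of all $C_?$ and $C'_?$, generate a finite local $\Lambda$-algebra. A *component* is a prime of this algebra lying over $(0)$. We view it as the germ of a rigid space at the point $z_0$ given by $\mathfrak m$. We call it *critical* if it comes from $C_?$, and *ordinary* if it comes from $C'_?$. We call it *Eisenstein* if it occurs in the boundary cohomology, and *cuspidal* otherwise.

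By a *classical point* we mean a point $z$ close to $z_0$ whose weight is dominant and very regular. Such points accumulate at $z_0$ and are Zariski dense in each component. We may always discard those lying in a given proper analytic subset. By the control theorem, they occur in classical cohomology.

At a classical point, write $\kappa_i(z)$ for the numbers attached to its weight, which is $\nu$ or $\nu-\alpha$. The valuations of the $\varphi_i$ are far apart, so $\tilde\rho_z|_{\Gamma_{\mathfrak p}}$ is crystalline. Weak admissibility gives it a filtration with decreasing Hodge–Tate weights.

- On an ordinary component, the graded pieces are characters of weights $\kappa_i(z)$. The pair $(\kappa_{r+1},\kappa_{r+2})$ tends $p$-adically to $(0,1)$.
- On a critical component, the two middle characters are replaced by an irreducible two-dimensional piece. The pair $(\kappa_{r+1},\kappa_{r+2})$ tends to $(1,0)$.

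**Lemma 5.1.** *Suppose that along a sequence of classical points $z\to z_0$, the representation $\tilde\rho_z$ contains a character $\chi_z\to1$. Then the component is ordinary and Eisenstein, and $\chi_z$ has Weil weight $<-1$.*

*Proof.* The Hodge–Tate weight of $\chi_z$ at $\mathfrak p$ tends to $0$, so it is one of the two middle weights. This excludes critical components. On an ordinary component, $\chi_z$ has weights $\kappa_{r+1}$ at $\mathfrak p$ and $1-\kappa_{r+2}$ at $\bar{\mathfrak p}$. Its Weil weight is thus $-1-(\kappa_{r+1}-\kappa_{r+2})$. By (F2), the point is not cuspidal. ∎

Let $T$ be the image of the Hecke algebra in the product of the residue fields of the cuspidal components. It is reduced, and it is finite and torsion-free over $\Lambda$.

**Proposition 5.2.** *Consider the cohomology of $C$ and $C'$ over $\mathrm{Frac}\,\Lambda$.*

1. *Eisenstein components do not contribute to the parts $[1]$ and $[2]$.*
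2. *Cuspidal components contribute only in degree $d$, and there the Hecke algebra acts through $T$.*

*Proof.* (1) Along a sequence of classical points of an Eisenstein component, $\tilde\rho_z$ decomposes as in (F1). After passing to a subsequence, the traces of the summands converge. By (A3), we then have $\tilde\rho_z=\chi_z\oplus\rho_z\oplus\chi'_z$, with $\chi_z\to1$, $\chi_z'\to\epsilon$, and $\rho_z$ attached to a cusp form on $G$.

By (F3), the eigenvalues of $\mathrm{Fr}$ on the part $[1]$ are among those of $\chi_z\rho_z$. These have weight $<-2$ by Lemma 5.1. The eigenvalues on the part $[2]$ are among those of $\chi_z\chi_z'\oplus\wedge^2\rho_z$, and have weight $-2$. By (F4), the twisted cohomology of $Y$ has weights $\ge-2$. Its weight $-2$ part comes from intersection cohomology, which is cuspidal. So both parts vanish.

(2) At a general classical point, the cohomology is cuspidal and lies in degree $d$. The spherical operators act semisimply on it. So do the $U_i$, because the $\varphi_i$ are distinct. The claim follows by density. ∎

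Let $L$ and $L'$ be the images of $H^d(C)$ and $H^d(C')$ in the cuspidal parts of their generic fibres. They are $T[\Gamma_F]$-modules. The traces of the $\tilde\rho_z$ interpolate to a pseudocharacter $\Gamma_F\to T$ lifting that of $1\oplus\rho\oplus\epsilon$.

### 5.2. The standard lattice

**Proposition 5.3.** *This pseudocharacter is the trace of a representation on a free $T$-module $\mathcal V$ with the following properties.*

1. *There is a $\mathrm{Fr}$-stable decomposition $\mathcal V=\mathcal V_+\oplus\mathcal V_0\oplus\mathcal V_-$ into ranks $1,N,1$. The image $S$ of $T[\Gamma_F]$ contains every endomorphism preserving the flag $\mathcal V_-\subseteq\mathcal V_0\oplus\mathcal V_-$. Modulo $\mathfrak m$ this flag is stable, with graded pieces $\epsilon,\rho,1$.*
2. *Let $I\subseteq T$ be the smallest ideal modulo which $\mathcal V_-$ is stable. There is an ideal $\mathfrak h\subseteq T$ such that*
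$$\mathfrak hL'=0,\qquad t\in I\mathfrak h+\mathrm{Ann}_T(L).$$

*Proof.* Let $S$ be the quotient of $T[\Gamma_F]$ by the kernel of the pseudocharacter. By [BC, Theorem 1.4.4], it is a generalized matrix algebra inside $M_n(\mathrm{Frac}\,T)$. Index its blocks by $+,0,-$, corresponding to $1,\rho,\epsilon$, and let $A_{ij}$ be its fractional ideals. For $\{i,j,k\}=\{+,0,-\}$, the space
$$\mathrm{Hom}_T(A_{ij}/A_{ik}A_{kj},E)$$
is the space of those extensions of constituent $j$ by constituent $i$ which are $S$-modules [BC, Theorem 1.5.5]. An element of $S$ is zero if it acts as zero at the classical points.

*Step 1: the places above $p$.* Choose an inertia element $\gamma$ at $\mathfrak p$ with $\epsilon(\gamma)$ of infinite order. Its eigenvalues at $z_0$ are distinct. So $T[\gamma]$ contains idempotents $f_1,\dots,f_r,f_+,f_-,f_{r+3},\dots,f_n$, where $f_+$ belongs to $1$ and $f_-$ to $\epsilon$.

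By §5.1, $\Gamma_{\mathfrak p}$ is block upper triangular for these idempotents, with a single $2\times2$ block $\sigma$ on $f_++f_-$. On ordinary components we also have $f_-gf_+=0$ for $g\in\Gamma_{\mathfrak p}$.

On the union of the critical components, $\sigma$ is a generically irreducible refined family. It deforms $1\oplus\epsilon$, and its distinguished Frobenius eigenvalue $\varphi_{r+1}$ belongs to the character $1$. Theorems 4.3.2 and 4.3.6 of [BC] give two statements.

- Modulo the reducibility ideal of $\sigma$, the weight of the character lifting $1$ differs from $\kappa_{r+1}$ by a constant. This weight is $\kappa_{r+2}$. So $t$ lies in the reducibility ideal of $\sigma$.
- Every extension of $1$ by $\epsilon$ given by a $T$-linear form in the entries $f_-gf_+$, for $g\in\Gamma_{\mathfrak p}$, has a crystalline period with $\varphi=1$. So it is crystalline.

The same holds at $\bar{\mathfrak p}$ by symmetry.

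*Step 2: the other places.* Let $v\nmid p$. Inertia at $v$ acts in $S$ through a finite group and a nilpotent operator. Let $\mathcal N\in S$ be the product of this operator with the projector onto the invariants of the finite group. Let $k$ be the rank of $\mathcal N$ on $\rho$. By Lemma A.2, its rank at classical points is at most $k$.

Choose $a$ in the $(0,0)$ block of $S$ such that $a\mathcal N$ is an idempotent of rank $k$ on $\rho$. The characteristic polynomial of $a\mathcal N$ is then $X^{n-k}P(X)$, with $P(0)$ a unit. At classical points $a\mathcal N$ and $\mathcal N$ have the same kernel, so $\mathcal NP(a\mathcal N)=0$. Hence $\mathcal N\in SaS$. It follows that every $S$-module extension of $1$ by $\epsilon$ is unramified at $v$.

*Step 3: cyclicity.* By Steps 1 and 2, such extensions lie in $H^1_f(F,E(1))=\mathcal O_F^\times\otimes E=0$. So $A_{-+}=A_{-0}A_{0+}$.

Now take an $S$-module extension of $1$ by $\rho$. Its class is trivial away from $p$, by purity. At a place above $p$, Step 1 shows that it comes from the subrepresentation of $\rho$ whose Hodge–Tate weights are $\ge3$. So it lies in $H^1_f(F,\rho)$. Dually, the $S$-module extensions of $\rho$ by $\epsilon$ lie in $H^1_f(F,\rho^\vee(1))$.

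Both spaces have dimension at most one. Also $A_{0-}A_{-+}\subseteq\mathfrak mA_{0+}$ and $A_{-+}A_{+0}\subseteq\mathfrak mA_{-0}$. Nakayama's lemma gives
$$A_{0+}=T\xi,\qquad A_{-0}=T\xi',\qquad A_{-+}=T\xi\xi'.$$

*Step 4: conclusion.* If $\xi$ or $\xi'$ vanished on a component, a character lifting $1$ or $\epsilon$ would split off there. By conjugate self-duality one lifting $1$ would, and this contradicts Lemma 5.1. So $\xi$ and $\xi'$ are nonzerodivisors, and $\mathcal V=Sf_+$ is free of rank $n$.

This gives (1). Indeed, all lifts of the three block idempotents are conjugate under $S^\times$, and we may use those in $T[\mathrm{Fr}]$. For the same reason, $I$ does not depend on the choice of lifts.

Let $\mathfrak h$ be generated by the matrix entries $f_-gf_+$ on $\mathcal V$, for $g\in\Gamma_{\mathfrak p}$. It kills $L'$ by Step 1. The entries $f_+gf_-$ lie in $I$, so the reducibility ideal of $\sigma$ lies in $I\mathfrak h$. Step 1 now gives (2). ∎

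### 5.3. The exterior square

**Lemma 5.4.** *Let $\mathfrak q$ be a prime of $T$.*

1. *If $I\subseteq\mathfrak q$, then the whole flag is stable modulo $\mathfrak q$.*
2. *If $I\not\subseteq\mathfrak q$ and $\mathfrak q\cap\Lambda$ has height at most one, then $\wedge^2\mathcal V\otimes k(\mathfrak q)$ is absolutely irreducible.*
3. *If $\mathfrak q$ is minimal, then $\Gamma_F$ has Zariski dense image in $\mathrm{GL}_n$ over $k(\mathfrak q)$.*

*Proof.* By Proposition 5.3, the only possible proper subrepresentations are the two steps of the flag. If exactly one were stable, there would be a unique constituent of dimension one. It would be conjugate self-dual, which neither $1$ nor $\epsilon$ is. This proves (1), and it shows that $\mathcal V\otimes k(\mathfrak q)$ is absolutely irreducible when $I\not\subseteq\mathfrak q$. By Lemma 5.1, this applies to all minimal primes.

For (2), choose a very general closed point $z$ on the germ defined by $\mathfrak q$. Then $\mathcal V_z$ is absolutely irreducible. Its Sen weights at $\mathfrak p$ are distinct and span a $\mathbb Q$-vector space of dimension at least $n-1$. By Sen's theorem, the connected monodromy group $\mathcal G$ has rank at least $n-1$ and acts without multiplicities.

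Suppose that $\mathcal G$ acts reducibly. Then $\mathcal V_z$ is induced from one of finitely many fields, so its trace vanishes on one of finitely many open cosets. Since $z$ is general, the trace of $1\oplus\rho\oplus\epsilon$ also vanishes on that coset. This is impossible, because the trivial character occurs exactly once in its restriction to any open subgroup.

So $\mathcal G$ acts irreducibly and has semisimple rank at least $n-2$. For $n\ge6$ this forces $\mathcal G\supseteq\mathrm{SL}_n$, which proves (2). For minimal $\mathfrak q$ the rank is $n$, which proves (3). ∎

**Corollary 5.5.** *The generic fibre of $L$ is $\wedge^2\mathcal V\otimes_T\mathcal M$ for a $\mathrm{Frac}\,T$-module $\mathcal M$ with trivial Galois action. The same holds for $L'$.*

*Proof.* By (F3), density of classical points and the Chebotarev theorem, each $g\in\Gamma_F$ acting on $L\oplus L'$ is killed by its characteristic polynomial on $\wedge^2\mathcal V$. Apply Lemma 5.4(3) and Lemma A.1. ∎

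## 6. Proof of the main theorem

Write $\wedge^2\mathcal V=A\oplus B\oplus B'\oplus D$, where
$$A=\mathcal V_+\wedge\mathcal V_0,\qquad B=\mathcal V_+\wedge\mathcal V_-,\qquad B'=\wedge^2\mathcal V_0,\qquad D=\mathcal V_0\wedge\mathcal V_-.$$
The parts $[1],[2],[3]$ are $A$, $B\oplus B'$ and $D$.

### 6.1. Multiplicities

Put $\mathcal H^{[k]}=H^d(C^\flat)^{[k]}$.

**Proposition 6.1.** *Let $k\in\{1,2\}$.*

1. *$L^{[k]}$ and $L'^{[k]}$ are free over $\Lambda$, and there is an exact sequence*
$$0\to L'^{[k]}/t\to L^{[k]}/t\to\mathcal H^{[k]}\to0 .$$
*The module $\mathcal H^{[k]}$ is free over $\Lambda/t$, with fibre $\mathsf H^{d,[k]}$.*
2. *$\mathcal H^{[2]}=H^d(C_c^\flat)^{[2]}$.*
3. *$L$ has a $T[\Gamma_F]$-quotient $Q$ with $Q=Q^{[1]}\simeq\mathcal H^{[1]}$. Moreover $R_\pi\simeq\rho$.*
4. *The projection $L^{[k]}\to L^{[k]}/IL^{[k]}$ factors through $\mathcal H^{[k]}$.*

*Proof.* Let $\chi_k=\sum_i(-1)^{i-d}\dim\mathsf H^{i,[k]}$. By Propositions 4.1 and 5.2, it equals $\operatorname{rank}L^{[k]}-\operatorname{rank}L'^{[k]}$. By Corollary 5.5, there is an integer $m$ with
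$$\chi_1=Nm,\qquad\chi_2=\Big(1+\binom N2\Big)m.$$
Corollary 2.3 and Proposition 3.3 give $\chi_2>0$, so $\chi_1\ge N$. Corollary 2.3(2) now forces
$$\mathsf H^{d+1,[1]}=0,\qquad\mathsf H^{d,[1]}\xrightarrow{\ \sim\ }R_\pi .$$

So $C^{\flat,[k]}$ is a free module placed in degree $d$. By Proposition 4.2, the same holds for $C'^{[k]}$, and hence for $C^{[k]}$. By Proposition 5.2, the last two modules are $L'^{[k]}$ and $L^{[k]}$. This proves (1).

By Proposition 2.2, $C_\partial^{\flat,[2]}=0$, which gives (2). The same proposition shows that $Q=H^d(C^\flat_\partial)$ equals $Q^{[1]}$ and is free over $\Lambda/t$, with fibre $R_\pi$. So $\mathcal H^{[1]}\to Q$ is an isomorphism. The map $H^d(C)\to Q$ factors through $L$, because the kernel of $H^d(C)\to L$ has no part $[1]$. The constituents of $R_\pi$ are therefore among those of $\wedge^2(1\oplus\rho\oplus\epsilon)$. Comparing weights gives $R_\pi\simeq\rho$.

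For (4), let $y\in L^{[k]}$ map to zero in $\mathcal H^{[k]}$. Since $\mathfrak hL'=0$, we have $\mathfrak hy\subseteq tL^{[k]}$. By Proposition 5.3(2),
$$ty\in I\mathfrak hy\subseteq tIL^{[k]}.$$
Cancelling $t$ gives $y\in IL^{[k]}$. ∎

### 6.2. Determination of the lattice

We now choose $\mathrm{Fr}$. Consider the finitely many primes $\mathfrak r\supseteq I$ in the support of $L$ which lie over $\mathfrak c$. Modulo $\mathfrak r$, the constituents of $\mathcal V$ are $\chi_+,\rho_{\mathfrak r},\chi_-$. We impose the following condition.

- **(P)** For each such $\mathfrak r$, neither $\chi_+\chi_-(\mathrm{Fr})$ nor $\epsilon(\mathrm{Fr})$ is an eigenvalue of $\mathrm{Fr}$ on $\wedge^2\rho_{\mathfrak r}$.

This is an open condition on an element of $\Gamma_F$. It holds for the inertia element $\gamma$ of §5.2. Indeed, on the line $\mathfrak c$ the character $\chi_+\chi_-$ has weight $1$, while each weight of $\wedge^2\rho_{\mathfrak r}$ is nonconstant or negative. So (P) can be arranged by the Chebotarev theorem.

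Let $e_B$ be the projector onto $B$, acting on $\wedge^2\mathcal V\otimes\mathcal M$. If $\rho$ is symplectic, it need not come from $T[\Gamma_F]$. Put $L^\circ=L^{[2]}\cap\ker e_B$.

**Theorem 6.2.** *There is $g_0\in\Gamma_F$ such that $L^{[2]}$ is the sum of $L^\circ$ and the projection of $g_0L^{[1]}$ to $L^{[2]}$. Moreover, every prime in the support of $\mathcal H^{[2]}$ contains $I$.*

*Proof.* Let $\mathcal S$ be the image of $T[\Gamma_F]$ in $\mathrm{End}(\wedge^2\mathcal V)$. By (A3) and Nakayama's lemma, it contains $\mathrm{End}(A)$ and $\mathrm{End}(D)$. So $L^{[1]}=A\otimes M$ for a lattice $M\subseteq\mathcal M$, and $M$ is free over $\Lambda$. Write $e_BL=B\otimes M_B$.

Choose a basis $v_+,v_1,\dots,v_N,v_-$ of $\mathcal V$ adapted to its decomposition. Modulo $\mathfrak m$, the coefficient of $v_+\wedge v_-$ in $g(v_+\wedge v_i)$ is the matrix entry $g_{-i}$. By Proposition 5.3(1), this is nonzero for some $i$ and some $g=g_0$. So
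$$e_Bg_0L^{[1]}=B\otimes M,$$
and in particular $M\subseteq M_B$. The first assertion amounts to $M=M_B$. Since $M$ is free over the regular ring $\Lambda$, it suffices to check this at each prime $\mathfrak q$ in the support of $L$ which lies over a prime of height one.

*Case 1: $I\not\subseteq\mathfrak q$.* By Lemma 5.4, $\mathcal S_{\mathfrak q}$ is the full matrix algebra. So $L_{\mathfrak q}=\wedge^2\mathcal V\otimes M_{\mathfrak q}$, and $M_{B,\mathfrak q}=M_{\mathfrak q}$.

In this case we also have $Q_{\mathfrak q}=0$, since $Q$ has no part $[2]$. The module $L'_{\mathfrak q}$ has the same form as $L_{\mathfrak q}$. By Proposition 6.1(1), the lengths of $\mathcal H^{[2]}_{\mathfrak q}$ and $\mathcal H^{[1]}_{\mathfrak q}\simeq Q_{\mathfrak q}$ are therefore proportional. So $\mathcal H^{[2]}_{\mathfrak q}=0$. As $\mathcal H^{[2]}$ is free over $\Lambda/t$, this proves the second assertion.

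*Case 2: $I\subseteq\mathfrak q$.* Then $t\in\mathfrak q$ by Proposition 5.3(2). By going up, $\mathfrak q$ is contained in one of the primes $\mathfrak r$. So (P) shows that $e_B\in T_{\mathfrak q}[\mathrm{Fr}]$. We localize everything at $\mathfrak q$.

Let $\mathfrak a$ be the ideal generated by the matrix entries of $\mathcal S$ from $B$ to $A$. We claim that $I\subseteq\mathfrak a$. Some entry $g_{i+}$ is a unit, so the submodule generated by $B$ contains $D$. Hence $\mathfrak a$ contains all entries from $B\oplus D$ to $A$. These are
$$g_{++}g_{i-}-g_{i+}g_{+-},\qquad g_{+i}g_{j-}-g_{ji}g_{+-}\qquad(g\in\Gamma_F).$$
By Lemma 5.4(1), $g_{+i}\in\mathfrak q$, while $g_{++}$ and the matrix $(g_{ji})$ are invertible. The second expression gives $g_{+-}\in\mathfrak a+\mathfrak qI$. The first then gives $g_{i-}\in\mathfrak a+\mathfrak qI$. These entries generate $I$, so the claim follows from Nakayama's lemma.

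By the claim, $A\otimes IM_B$ lies in the Galois submodule of $L$ generated by $L^{[2]}$. So $IM_B\subseteq M$, and $A\otimes IM_B$ maps to zero in $Q$. Writing $\ell$ for length over $T_{\mathfrak q}$, we obtain
$$\ell(M/IM_B)\ge\ell(\mathcal H^{[1]})/N .$$

Two lattices in the same space have quotients by $t$ of the same length. Apply this to $M$ and $M_B$, and to their analogues for $L'$. Proposition 6.1(1) then gives $\ell(e_B\mathcal H^{[2]})=\ell(\mathcal H^{[1]})/N$. By Proposition 6.1(4),
$$\ell(M_B/IM_B)\le\ell(e_B\mathcal H^{[2]})=\ell(\mathcal H^{[1]})/N .$$
The two inequalities force $M=M_B$. ∎

### 6.3. Conclusion

**Proposition 6.3.** *The period $\mathcal P$ does not extend to a $\Gamma_F$-equivariant map $\mathsf H^d\to E(1)$.*

*Proof.* We first show that $\mathcal P$ kills the image of $L^\circ$ in $\mathsf H^{d,[2]}$. Let $P_{B'}\in T[X]$ be the characteristic polynomial of $\mathrm{Fr}$ on $B'$. Then $P_{B'}(\mathrm{Fr})$ kills $L^\circ$.

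By Theorem 6.2 and (P), the element $P_{B'}(\epsilon(\mathrm{Fr}))$ acts invertibly on $\mathcal H^{[2]}\otimes_\Lambda\mathrm{Frac}(\Lambda/\mathfrak c)$. So the image of $L^\circ$ in this space lies in the image of $\mathrm{Fr}-\epsilon(\mathrm{Fr})$. By Proposition 6.1(2), the maps $\Phi_m$ of Proposition 4.3 are defined on $\mathcal H^{[2]}$. By equivariance they kill $L^\circ$. Hence so do the $\mathcal P_m$, and so does their limit $\mathcal P$.

Suppose that $\mathcal P'$ is an equivariant extension of $\mathcal P$. It vanishes on every part other than $[2]$, so it induces an equivariant functional on $L$. This functional kills $L^{[1]}$, hence $g_0L^{[1]}$, and hence the projection of $g_0L^{[1]}$ to $L^{[2]}$. It also kills $L^\circ$. By Theorem 6.2 it kills $L^{[2]}$. Since $L^{[2]}$ surjects onto $\mathsf H^{d,[2]}$, this contradicts Proposition 3.3. ∎

*Proof of Theorem 1.2.* Propositions 2.4 and 6.3 give $\Theta(\pi^\vee)\ne0$. All the hypotheses are stable under $\pi\mapsto\pi^\vee$, so $\Theta(\pi)\ne0$ as well. By Proposition 6.1(3), $\Theta(\pi)$ is a subspace of $H^1_f(F,\rho)$, which has dimension at most one. ∎

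*Proof of Theorem 1.4.* The image of $\rho_f|_{\Gamma_F}$ has Zariski closure $\mathrm{GL}_2$, so (A3) holds. By Newton–Thorne [NT] and base change, $\rho$ comes from a cuspidal $\Pi$. It satisfies (A2), and $h_r=-h_{r+1}=\frac{k-1}2\ge\frac52$. Apply Lemma 3.2 and Theorem 1.2. ∎

## Appendix A. Two lemmas

The first lemma is a case of a semisimplicity criterion of Nekovář [Nek].

**Lemma A.1.** *Let $\mathcal V$ and $L$ be finite-dimensional representations of a group $\Gamma$ in characteristic zero. Suppose that $\Gamma$ has Zariski dense image in $\mathrm{GL}(\mathcal V)$, and that each $g\in\Gamma$ acting on $L$ is killed by its characteristic polynomial on $\wedge^2\mathcal V$. Then $L$ is a direct sum of copies of $\wedge^2\mathcal V$.*

*Proof.* The hypothesis extends to the Zariski closure $\mathcal G$ of $\Gamma$ in $\mathrm{GL}(\mathcal V)\times\mathrm{GL}(L)$. So the kernel $\mathcal U$ of $\mathcal G\to\mathrm{GL}(\mathcal V)$ is unipotent, and $\mathcal G=\mathrm{GL}(\mathcal V)\ltimes\mathcal U$. The weights of $L$ are among those of $\wedge^2\mathcal V$, so the conclusion holds for the action of $\mathrm{GL}(\mathcal V)$.

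It remains to show that $\mathcal U=1$. The center of $\mathrm{GL}(\mathcal V)$ acts trivially on $\mathrm{Lie}\,\mathcal U\subseteq\mathrm{End}(L)$. So if $\mathcal U\ne1$, some $u\ne0$ in its Lie algebra is fixed by a maximal torus. For general $g$ in this torus, $g\exp(u)$ is not semisimple on $L$, yet it is killed by a separable polynomial. This is a contradiction. ∎

**Lemma A.2.** *Let $I_v$ be the inertia group at a place $v\nmid p$. At classical points $z$ of cuspidal components, sufficiently close to $z_0$, we have $\dim\tilde\rho_z^{I_v}\ge\dim\rho^{I_v}+2$.*

*Proof.* Only the places above $\Sigma$ matter. Suppose that the inequality fails along a sequence $z\to z_0$. Each $z$ comes from a tempered cuspidal representation $\tilde\pi_z$ on whose $K$-invariants $e$ is a nonzero idempotent.

Up to unramified twist, only finitely many discrete series of Levi subgroups contribute at level $K_\Sigma$. So after passing to a subsequence, $\tilde\pi_{z,\Sigma}\subseteq\mathrm{Ind}(\delta\otimes\psi_z)$, with $\delta$ fixed and $\psi_z$ unramified. The algebra $\mathcal R$ is finite over $\Lambda$, and the map from unramified characters to the Bernstein variety is finite. So we may assume that $\psi_z$ converges $p$-adically to some $\psi$.

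By compactness of Grassmannians, we may also assume that the subspaces $\tilde\pi_{z,\Sigma}^{K_\Sigma}$ converge. The limit is a submodule of $\mathrm{Ind}(\delta\otimes\psi)^{K_\Sigma}$. It is an $\mathcal R$-module on which $e\ne0$. Hence $J_\Sigma$ is a subquotient of $\mathrm{Ind}(\delta\otimes\psi)$.

Let $q$ be the prime below $v$. The inverse standard $L$-factor of a subquotient of an induced representation divides that of the inducing datum [Yam, §6]. The degree of the latter does not depend on the unramified twist. So
$$\deg L(s,J_q)^{-1}\le\deg L(s,\tilde\pi_{z,q})^{-1}.$$
The parameter of $J_q$ is that of $1\oplus\rho\oplus\epsilon$. By (F2), this inequality is the one we assumed to fail. ∎
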